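\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bS}{\overline{\Sigma}}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Complete Hermitian, Ricci-flat metrics]{Complete Hermitian, Ricci-flat metrics on complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Biquard and Gauduchon classified the Hermitian, Ricci-flat, toric ALF metrics in dimension four, and Oliveira and Sena-Dias replaced the ALF hypothesis by conditions on a moment polytope. We prove a classification which needs no assumption on symmetry, curvature, volume growth or topology. A complete Hermitian, Ricci-flat metric on a complex surface is either K\"ahler, or a Kerr, Chen--Teo or Taub-bolt metric, or the Taub-NUT or Eguchi--Hanson metric with reversed orientation. In particular, the Bando--Kasue--Nakajima conjecture holds for Hermitian metrics.
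\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most of the explicit complete Ricci-flat four-manifolds are Hermitian: they carry a complex structure which preserves the metric. When the complex structure is parallel the metric is locally hyperk\"ahler. Examples are then plentiful, and some have infinite topological type \cite{AKL}. When it is not parallel, only a handful of examples are known. They are the Kerr metrics, among which we count the Schwarzschild metric; the Taub-bolt metric, with either orientation; the Taub-NUT and Eguchi--Hanson metrics with \emph{reversed} orientation, meaning the one opposite to the hyperk\"ahler orientation; and the Chen--Teo metrics \cite{CT}, which Aksteiner and Andersson \cite{AA} found to be Hermitian. We regard each of these families as closed under scaling.

Using an ansatz of Tod \cite{T}, Biquard and Gauduchon showed that nothing else occurs among toric ALF metrics. We recall the definition of these in Section \ref{sec:alf}.

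\begin{thm}[Biquard--Gauduchon {\cite[Theorem A]{BG}}]\label{thmBG}
A smooth Hermitian, Ricci-flat, toric ALF metric which is not K\"ahler is a Kerr metric, a Chen--Teo metric, the Taub-bolt metric or the reversed Taub-NUT metric.
\end{thm}

These metrics are conformal to extremal K\"ahler metrics. Oliveira and Sena-Dias \cite[Theorem 1.4]{OSD} arrived at the same list without prescribing asymptotics. They consider toric metrics on the complement $M\setminus D$ of an invariant divisor in a compact toric K\"ahler surface. They assume that the class of the conformal K\"ahler form comes from $M$, and they restrict the position of the extremal vector field relative to the two non-compact edges of the moment polytope.

In another direction, Li replaced both the torus action and the ALF condition by finiteness of the energy $\int|\mathrm{Rm}|^2$. The next statement collects his results and one of Araneda and Lucietti.

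\begin{thm}[Li \cite{Li1,Li2}, Araneda--Lucietti \cite{AL}]\label{thmLi}
Let $g$ be a complete Hermitian, Ricci-flat metric with finite energy and non-zero self-dual Weyl curvature. Then $g$ is either one of the metrics in Theorem \ref{thmBG} or ALE. If it is ALE, and either its group at infinity lies in $SU(2)$ or it is simply connected and toric, then it is the reversed Eguchi--Hanson metric.
\end{thm}

Ozuch \cite{O} has recently proved that a complete Ricci-flat four-manifold has finite energy exactly when $b_2$ is finite. To our knowledge, two cases have thus remained open: manifolds with infinite $b_2$, and non-toric ALE manifolds with a general group at infinity. The aim of this paper is to settle both and complete the classification.

\begin{thm}\label{thm_main}
Let $(X,J)$ be a connected complex surface and $g$ a complete, Ricci-flat, $J$-Hermitian metric on $X$. Then either $(g,J)$ is K\"ahler, or $(X,g)$, oriented by $J$, is isometric to one of the following:
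\begin{itemize}
\item a Kerr metric;
\item a Chen--Teo metric;
\item the Taub-bolt metric, with either orientation;
\item the reversed Taub-NUT metric;
\item the reversed Eguchi--Hanson metric.
\end{itemize}
\end{thm}

The curvature is not even assumed to be bounded. Bando, Kasue and Nakajima \cite{BKN} conjectured that every simply connected Ricci-flat ALE four-manifold is hyperk\"ahler for one of its orientations. The first four families above have cubic volume growth, so we obtain the Hermitian case of this conjecture.

\begin{cor}
The reversed Eguchi--Hanson metric is the only Hermitian, non-K\"ahler, Ricci-flat ALE metric in dimension four. In particular, a simply connected Hermitian, Ricci-flat ALE four-manifold is hyperk\"ahler for one of its orientations.
\end{cor}

Completeness is not among the stated hypotheses of \cite{OSD}. The classification there is carried out when the extremal vector field is normal to neither non-compact edge. In that case the scalar curvature of the conformal K\"ahler metric, which is a multiple of $|W^+|^{1/3}$, tends to zero along $D$ \cite[Lemma 5.2]{OSD}. Our second theorem covers this situation with no torus action, compactification or cohomological condition.

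\begin{thm}\label{thm_main2}
Let $(X,J,g)$ be a connected Hermitian, Ricci-flat surface, not assumed to be complete. Suppose that $W^+\not\equiv0$ and that $\{|W^+|\geq\delta\}$ is compact for every $\delta>0$. Then $g$ is complete and belongs to one of the five families in Theorem \ref{thm_main}.
\end{thm}

The proofs are organised around a function $r$ proportional to $|W^+|^{-1/3}$. The vector field $K=J\nabla r$ is Killing, and the geometry transverse to $K$ in the level sets of $r$ is described by a solution $v$ of a Toda equation which increases with $r$. Our main observation, Lemma \ref{lem:average}, is that averaging $v$ over the levels between $s$ and $3s$ gives a transverse metric of Gauss curvature at least $1/2$. Together with Kiselman's minimum principle and a Bonnet--Myers argument, this shows in Section \ref{sec:proper} that $r$ is proper whenever $g$ is complete. In Section \ref{sec:end} we bound the number of zeros of $K$ and find the asymptotics of the metric. In Section \ref{sec:second} an inequality between the weights of $K$ shows that the limiting transverse metric has a rotation, and a convexity argument carries this symmetry into the interior. The weights then decide whether the metric is toric ALF or Eguchi--Hanson.

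The Toda equation is also the tool with which Li analyses ends of finite energy in \cite{Li2}, and weights of circle actions are used to constrain instantons in \cite{Li1,AADNS}. Our proofs do not depend on Theorem \ref{thmLi}, on \cite{O} or on \cite{OSD}. The only earlier classification we use is Theorem \ref{thmBG}.

\section{Background}

\subsection{Hermitian, Ricci-flat metrics}
Let $(X,J,g)$ be a connected Hermitian surface, oriented by $J$. Its Lee form $\theta$ is defined by $d\Omega=\theta\wedge\Omega$, where $\Omega=g(J\cdot,\cdot)$. Gradients, norms and $\Delta=\dv\nabla$ refer to $g$ unless we say otherwise.

\begin{thm}[\cite{AG,D}; see also \cite{L2}]\label{thm:D}
Suppose that $g$ is Ricci-flat.
\begin{enumerate}
\item If $W^+\equiv0$, then $d\theta$ is anti-self-dual and $2\dv\theta=|\theta|^2$.
\item If $W^+\not\equiv0$, then $W^+$ vanishes nowhere. There is a positive constant multiple $r$ of $|W^+|^{-1/3}$ such that $g_K=r^{-2}g$ is K\"ahler with respect to $J$ and $\scal(g_K)=6\varepsilon/r$, where $\varepsilon=\pm1$. The vector field $K=J\nabla r$ is real holomorphic, and is Killing for $g$ and $g_K$.
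\end{enumerate}
\end{thm}

Part (1) is read off from the formula for $W^+$ on a Hermitian surface, whose two components are $(d\theta)^+$ and the conformal scalar curvature $\scal(g)+3\dv\theta-\frac32|\theta|^2$. Part (2) combines the Riemannian Goldberg--Sachs theorem with Derdzi\'nski's work.

From now until Section \ref{sec:proofs} we assume that we are in case (2). The formula for the conformal change of scalar curvature gives
\begin{equation}\label{eq:lap}
\Delta(r^{-1})=-\varepsilon r^{-4},\qquad\text{equivalently}\qquad \Delta r=2r^{-1}|\nabla r|^2+\varepsilon r^{-2}.
\end{equation}
In particular $K\not\equiv0$, so $X^*=\{K\neq0\}$ is open, dense and connected. We put
$$
r_0=\inf r,\qquad N_c=\{r=c\},
$$
and write $\omega$ for the K\"ahler form of $g_K$. The flow of any Killing field of $g$ preserves $W^+$. Hence it preserves $r$, $K$ and the complex structure $J$, which corresponds to the simple eigenvalue of $W^+$.

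\subsection{The Toda equation}
The commuting fields $\nabla r$ and $K$ span a holomorphic foliation of $X^*$. The word \emph{leaf} will always refer to this foliation. Let $w=x+iy$ be a local holomorphic submersion which is constant along the leaves, and set $\Delta_0=\partial_x^2+\partial_y^2$. With $V=|K|^{-2}$ and $\eta=Vg(K,\cdot)$ we can write
\begin{equation}\label{eq:metric}
g=V\,dr^2+V^{-1}\eta^2+Vr^2\gamma,\qquad \gamma=e^v|dw|^2,
\end{equation}
where $V$ and $v$ are locally functions of $(w,r)$. The tensor $\gamma$ and its area form $\mu=e^vdx\wedge dy$ do not depend on the choice of $w$. We denote their restrictions to $N_c\cap X^*$ by $\gamma_c$ and $\mu_c$. The following equations are well known \cite{T,BG}:
\begin{gather}
v_r=\varepsilon r^{-2}V,\label{eq:mono}\\
\Delta_0v+(r^2e^v)_{rr}=0,\label{eq:toda}\\
d\eta=V_x\,dy\wedge dr+V_y\,dr\wedge dx+r^2(Ve^v)_r\,dx\wedge dy.\label{eq:deta}
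\end{gather}

To check the normalisations, note that \eqref{eq:metric} gives $\Delta(r^{-1})=-v_r/(Vr^2)$, so that \eqref{eq:mono} is \eqref{eq:lap}. Next put $H=-1/r$, $U=r^2V$ and $e^u=r^{-2}e^v$. Then
$$
g_K=U(dH^2+e^u|dw|^2)+U^{-1}\eta^2,\qquad \omega=dH\wedge\eta+V\mu
$$
is in the form of LeBrun's ansatz \cite{L1}, \cite[Section 3]{BG}, for which
$$
d\eta=U_x\,dy\wedge dH+U_y\,dH\wedge dx+(Ue^u)_H\,dx\wedge dy,\qquad
\scal(g_K)=-\frac{\Delta_0u+(e^u)_{HH}}{Ue^u}.
$$
The first identity is \eqref{eq:deta}. The second becomes \eqref{eq:toda} on substituting $\scal(g_K)=6\varepsilon/r$ and \eqref{eq:mono}.

\subsection{Polar sets}
A subset of a Riemann surface is \emph{polar} if it is locally contained in the set where a subharmonic function, not identically $-\infty$, equals $-\infty$. We use the following facts about a closed polar set $P$; see \cite{R}. It has Hausdorff dimension zero and does not disconnect any domain. A superharmonic function on the complement of $P$ which is locally bounded below near $P$ extends superharmonically across $P$. A continuous function which is holomorphic off $P$ is holomorphic.

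We also need Kiselman's minimum principle.

\begin{thm}[Kiselman \cite{K}]\label{thm:K}
Let $D\subset\bbC$ be a disc and $\Phi(w,t+it')$ a plurisubharmonic function on $D\times\bbC$ which does not depend on $t'$. Then $w\mapsto\inf_{t\in\bbR}\Phi(w,t)$ is subharmonic or identically $-\infty$.
\end{thm}

\subsection{Toric ALF metrics}\label{sec:alf}
In \cite[Section 1]{BG} a metric $g$ is called ALF if it has one end, of the form $(R_0,\infty)\times N$ with $N$ a finite quotient of $S^3$ or $S^1\times S^2$, on which
$$
|\nabla^j(g-g_0)|=O(R^{-1-j})\quad(j\geq0),\qquad g_0=dR^2+R^2\gamma_0+\eta_0^2 .
$$
Here norms and derivatives are taken with respect to $g_0$. The $1$-form $\eta_0$ on $N$ comes with a vector field $T_0$ such that $\eta_0(T_0)=1$ and $\iota_{T_0}d\eta_0=0$, and $\gamma_0$ is a $T_0$-invariant metric of curvature $1$ transverse to $T_0$. The metric is toric ALF if it has an isometric action of a $2$-torus which, on the end, comes from an action on $N$ that preserves $(\eta_0,T_0,\gamma_0)$ and has $T_0$ among its generators.

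\section{A positively curved transverse metric from $g$}

\begin{lemma}\label{lem:average}
Suppose that $\varepsilon=1$ and that $v$ is defined on $D\times[s_0,3s]$, where $D\subset\bbC$ is open and $0<s_0\leq s$. Set
$$
\bar v(w)=\int_1^3(1-|t-2|)\,v(w,st)\,dt .
$$
Then $v(\cdot,s)\leq\bar v\leq v(\cdot,3s)$, and
\begin{gather}
-\Delta_0\bar v=e^{v(\cdot,s)}-8e^{v(\cdot,2s)}+9e^{v(\cdot,3s)}\geq e^{\bar v},\label{eq:key}\\
\int_{s_0}^s r\sqrt{Ve^v}\,dr\leq s^{5/2}e^{\bar v/2}.\label{eq:length}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, $v$ increases with $r$. The weight $1-|t-2|$ has integral one, which gives the bounds on $\bar v$. Extended by zero, this weight has second derivative $\delta_1-2\delta_2+\delta_3$, so the equality in \eqref{eq:key} follows from \eqref{eq:toda}. Its right hand side is at least $e^{v(\cdot,3s)}\geq e^{\bar v}$. Finally $r\sqrt{Ve^v}=r^2\sqrt{(e^v)_r}$ by \eqref{eq:mono}, and \eqref{eq:length} follows from the Cauchy--Schwarz inequality.
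\end{proof}

Because the weight has integral one, $\bar\gamma=e^{\bar v}|dw|^2$ does not depend on the coordinate $w$. By \eqref{eq:key} it has Gauss curvature at least $1/2$. By \eqref{eq:metric} and \eqref{eq:length}, if a path has finite $\bar\gamma$-length, then its lift to $N_c$ orthogonal to $K$ has finite $g$-length for almost every $c\in[s_0,s]$.

\section{The function $r$ is proper}\label{sec:proper}

In this section $g$ is complete, and we prove the following.

\begin{prop}\label{prop:proper}
If $g$ is complete, then $\{r\leq c\}$ is compact for every $c$.
\end{prop}

\subsection{The gradient flow}
Fix a point $o\in X$. Let $\rho$ be the distance from $o$ and $B_R=\{\rho<R\}$. Let $\chi$ be a cut-off function equal to $1$ on $B_R$ and to $0$ outside $B_{2R}$, with $|\nabla\chi|\leq1/R$. By the Bishop--Gromov inequality, $\Vol B_R\leq CR^4$ and $\Vol B_{2R}\leq16\Vol B_R$.

\begin{lemma}\label{lem:flow}
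We have $\varepsilon=1$ and $\sup r=\infty$, and the vector field $\nabla r$ is complete.
\end{lemma}

\begin{proof}
Write $f=1/r$. If $\varepsilon=-1$ then $\Delta f=f^4$. Multiplying by $f^5\chi^6$ and integrating by parts,
$$
\int f^9\chi^6\leq C\int f^6\chi^4|\nabla\chi|^2\leq C\Big(\int f^9\chi^6\Big)^{2/3}\Big(\int|\nabla\chi|^6\Big)^{1/3}.
$$
Thus $\int_{B_R}f^9\leq CR^{-2}$ for all $R$, which is absurd. So $\varepsilon=1$ and $-\Delta f=f^4$. Multiplying this by $\chi^2/f$ gives $\int f^3\chi^2\leq\int|\nabla\chi|^2$. Hence $\inf f^3\leq16R^{-2}$ for all $R$, and $r$ is unbounded.

By Laplacian comparison $\rho^{-2}$ is subharmonic on $X\setminus\{o\}$. The maximum principle gives $f\geq(\min_{\rho=1}f)(\rho^{-2}-R^{-2})$ on $\{1\leq\rho\leq R\}$. Letting $R\to\infty$, we find $r\leq C_0(1+\rho)^2$ on $X$. Now let $\xi$ be an integral curve of $\nabla r$ and let $\ell(t)$ be the distance from $\xi(0)$ to $\xi(t)$. Since $(r\circ\xi)'=|\xi'|^2$,
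$$
\ell(t)^2\leq|t|\,\big|r(\xi(t))-r(\xi(0))\big|\leq C_0|t|\big(1+\rho(\xi(0))+\ell(t)\big)^2 .
$$
For $|t|\leq1/(4C_0)$ this gives $\ell(t)\leq1+\rho(\xi(0))$, so the curve stays in a compact set. All integral curves therefore exist on a common time interval, and $\nabla r$ is complete.
\end{proof}

It follows that $\nabla r$ and $K$ generate a holomorphic action of $\bbC$, in which $t+it'$ acts as $\exp(t\nabla r)\exp(t'K)$. Its orbits in $X^*$ are the leaves. Along a leaf, $r$ is independent of $t'$ and strictly increasing in $t$. So the values of $r$ on a leaf form an open interval, and each is attained on a single orbit of $K$.

\begin{lemma}\label{lem:polar}
Let $c>r_0$ and let $D\subset X^*$ be a holomorphic disc transverse to the leaves. The set $P_c$ of points of $D$ whose leaf misses $N_c$ is closed and polar. Moreover, $N_c\cap X^*$ is connected.
\end{lemma}

\begin{proof}
A leaf meets $N_c$ exactly when $r-c$ takes both signs on it, so $P_c$ is closed. The action gives a local biholomorphism $D\times\bbC\to X^*$. The pull-back of $\omega$ is invariant under translations in $t'$. It descends to $D\times(\bbC/2\pi i\bbZ)$, which is Stein and has $H^2=0$. After averaging a potential, we can write it as $2i\partial\bar\partial\Phi$ with $\Phi$ independent of $t'$. As $\iota_K\omega=d(1/r)$, we may subtract a multiple of $t$ from $\Phi$ so that $\Phi_t=-1/r$.

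For $e>0$ consider
$$
\Phi^e(w)=\inf_t\big(\Phi(w,t)+t/e\big).
$$
By Theorem \ref{thm:K} it is subharmonic or identically $-\infty$. The function in brackets is convex in $t$, with derivative $1/e-1/r$. So $\Phi^e(w)$ is finite if the leaf of $w$ meets $N_e$, and is $-\infty$ if $e$ is not in the closure of the set of values of $r$ on that leaf.

Suppose $P_c\neq D$. Some leaf through $D$ then meets both $N_{c-\delta}$ and $N_{c+\delta}$ for a small $\delta>0$. Hence $\Phi^{c-\delta}+\Phi^{c+\delta}$ is subharmonic and not identically $-\infty$. It equals $-\infty$ on $P_c$. Thus, for every $D$, either $P_c$ is polar or $P_c=D$.

By this dichotomy, the set of points of $X^*$ near which no leaf meets $N_c$ is both open and closed. It is not all of $X^*$, because $r(X^*)$ contains $(r_0,\infty)$. So it is empty and $P_c$ is always polar. The union of the leaves meeting $N_c$ therefore intersects every foliation box in a dense connected set, and so is connected. The gradient flow retracts it onto $N_c\cap X^*$.
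\end{proof}

\subsection{Compactness of the reduced levels}
Let $G$ be the closure of the flow of $K$ in the isometry group of $g$. It is either a torus or a closed subgroup isomorphic to $\bbR$. It acts properly and preserves $r$ and $J$. An element of $G$ which fixes a non-empty open subset of $N_c\cap X^*$ also fixes $\nabla r$ there, and so is the identity.

Fix $r_0<s_0<s$. We shall prove that $N_c/G$ is compact for almost every $c\in(s_0,s)$. By Sard's theorem we may disregard the critical values of $r$.

\begin{lemma}\label{lem:torus}
If $\dim G\geq2$, then $N_c$ is compact for almost every $c\in(s_0,s)$.
\end{lemma}

\begin{proof}
For a regular value $c$, the torus $G$ acts effectively on the connected $3$-manifold $N_c$, so its principal orbits are free. If $\dim G\geq3$, such an orbit is open and compact, hence equal to $N_c$.

Let $\dim G=2$, and complete $K$ to a basis $K,Y$ of the Lie algebra of $G$. The open set $X^0\subset X^*$ on which $G$ acts freely is a union of leaves. As $Y$ is orthogonal to $\nabla r$, it is nowhere tangent to the leaves in $X^0$. On a small transverse disc $D\subset X^0$ it induces a holomorphic vector field without zeros, which we write as $\partial_y$. The polar sets $P_c$ are invariant under the local flow of $\partial_y$, so they are empty. Thus every leaf in $X^0$ meets every level above $r_0$.

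Consequently $I=(N_c\cap X^0)/G$ does not depend on $c$. By the principal orbit theorem it is a connected $1$-manifold, dense in $N_c/G$ for regular $c$, and $x$ is a local coordinate on it. The function $\bar v$ depends only on $x$. Put $h=e^{\bar v/2}$ and $d\varrho=h\,dx$. Then \eqref{eq:key} reads $h_{\varrho\varrho}+h/2\leq0$. As $h>0$, Sturm comparison gives $\int_Ih\,dx\leq\sqrt2\pi$. By \eqref{eq:length}, the length $\int_Ic\sqrt{Ve^v}\,dx$ of $I$ in the quotient metric of $N_c/G$ is finite for almost every $c$. For these $c$ the closed set $N_c$ is bounded, hence compact.
\end{proof}

When $\dim G=1$ the idea is the same, but we must account for the leaves which do not cross all levels.

\begin{lemma}\label{lem:circle}
If $\dim G=1$, then $N_c/G$ is compact for almost every $c\in(s_0,s)$.
\end{lemma}

\begin{proof}
The quotient $\Sigma_c=(N_c\cap X^*)/G$ is a connected Riemann surface, on which $\gamma_c$ is a conformal orbifold metric. Call a leaf, or a point of $\Sigma_c$, \emph{exceptional} if its stabiliser in $G$ is non-trivial. Exceptional points are isolated in $\Sigma_c$. Every leaf meets a rational level, so there are countably many exceptional leaves. In this proof we write metrics in holomorphic coordinates on the Riemann surface $\Sigma_c$. Near a point $w=0$ with stabiliser $\bbZ_n$ we then have $\gamma_c=e^v|dw|^2$ with $v=(2/n-2)\log|w|+O(1)$. In particular $v$ is locally bounded below.

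Let $\Sigma^0$ be the set of non-exceptional leaves which meet both $N_{s_0}$ and $N_{3s}$. By Lemma \ref{lem:polar}, for each $c\in[s_0,3s]$ it is the complement of a closed polar set in $\Sigma_c$. So it is a connected Riemann surface, with a complex structure independent of $c$. It carries the smooth metric $\bar\gamma$. Let $d$ be the distance function of $\bar\gamma$, and let $\bS$ be the completion of $(\Sigma^0,d)$.

\medskip\noindent\emph{Step 1: for $c\in[s_0,s]$, the inclusion of $\Sigma^0$ in $\bS$ extends to an open embedding of $\Sigma_c$, which is locally H\"older continuous.}

Take a coordinate disc $D$ centred at any point of $\Sigma_c$, and let $P=D\setminus\Sigma^0$. On $D\setminus P$ the function $\bar v$ is superharmonic and at least $v(\cdot,c)$, so it extends superharmonically to $D$. As $P$ has measure zero, the inequality $-\Delta_0\bar v\geq e^{\bar v}$ holds on $D$ in the sense of measures. In particular $e^{\bar v}$ is locally integrable.

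Let $m=-\Delta_0\bar v/4\pi$. Near the origin $e^{\bar v}\geq C^{-1}|w|^{-2m(\{0\})}$, so $m(\{0\})<1$. Shrink $D$ so that $\kappa=m(D)<1$. The Riesz decomposition and Jensen's inequality give, on a smaller disc $D'$,
$$
e^{\bar v(w)/2}\leq C\exp\Big(-\int_D\log|w-\zeta|\,dm(\zeta)\Big)\leq\frac C\kappa\int_D|w-\zeta|^{-\kappa}\,dm(\zeta).
$$
A straight segment in $D'$ of Euclidean length $\ell$ therefore has $\bar\gamma$-length at most $C\ell^{1-\kappa}$. Since $P$ has dimension zero, almost every ray from a point outside $P$ misses $P$. So any $w,w'\in D'\setminus P$ are joined in $D'\setminus P$ by two segments of length at most $|w-w'|$, and
$$
d(w,w')\leq C|w-w'|^{1-\kappa}.
$$
Hence the inclusion extends to a locally H\"older map $\Sigma_c\to\bS$.

Since $\bar\gamma\geq\gamma_c$, this map does not decrease distances when $\Sigma_c$ is given the distance of $\gamma_c$. It is therefore an embedding. A point of $\bS$ close to the image of $p\in\Sigma_c$ is the limit of a sequence in $\Sigma^0$ which is $\gamma_c$-Cauchy and lies in a small compact $\gamma_c$-ball around $p$. So the image is open. From now on we regard $\Sigma_c$ as a subset of $\bS$.

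\medskip\noindent\emph{Step 2: each $p\in\bS$ lies in $\Sigma_c$ for almost every $c\in[s_0,s]$.}

There is a path in $\Sigma^0$ of finite $\bar\gamma$-length which converges to $p$. By \eqref{eq:length}, for almost every regular value $c$ its lift to $N_c$ orthogonal to $K$ has finite length. As $g$ is complete, the lift converges in $N_c$, and so $p\in\Sigma_c$.

Thus the open sets $\Sigma_c$ cover $\bS$. Their complex structures agree off closed polar sets, hence everywhere. So $\bS$ is a connected Riemann surface, $\bS\setminus\Sigma^0$ is closed and polar, and in every chart $\bar v$ is superharmonic with $-\Delta_0\bar v\geq e^{\bar v}$.

\medskip\noindent\emph{Step 3: $\bS$ is compact.}

If not, its universal cover $\mathcal D$ is the plane or the unit disc. Pull $\bar\gamma$ back to $e^{\bar v}|dw|^2$ on $\mathcal D$, and exhaust $\mathcal D$ by relatively compact discs $\mathcal D_j$ centred at $0$. Convolution with radial mollifiers of decreasing radii gives smooth functions $v_j$, defined near $\overline{\mathcal D}_j$, which increase to $\bar v$ at every point. By Jensen's inequality $-\Delta_0v_j\geq e^{v_j}$, so $e^{v_j}|dw|^2$ has curvature at least $1/2$. By the Bonnet--Myers argument, a shortest path $\xi_j$ from $0$ to $\partial\mathcal D_j$ for this metric has length at most $\sqrt2\pi$.

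Let $\gamma'$ be the Euclidean or the hyperbolic metric, whichever is complete on $\mathcal D$. Write $e^{v_j}|dw|^2=\lambda_j^2\gamma'$ and $e^{\bar v}|dw|^2=\lambda^2\gamma'$, and parametrise $\xi_j$ by $\gamma'$-arclength. The $\gamma'$-lengths tend to infinity, so a subsequence converges locally uniformly to a $1$-Lipschitz path $\xi\colon[0,\infty)\to(\mathcal D,\gamma')$. For fixed $T$ and large $i\leq j$ we have $\int_0^T\lambda_i(\xi_j)\,dt\leq\sqrt2\pi$. Letting $j$, $i$ and $T$ tend to infinity in this order gives
\begin{equation}\label{eq:finite}
\int_0^\infty\lambda(\xi(t))\,dt\leq\sqrt2\pi .
\end{equation}

Let $\bar\xi$ be the projection of $\xi$ to $\bS$. Fix $t_1<t_2$ and put $h(t)=d(\bar\xi(t_1),\bar\xi(t))$. By Step 1 the function $d(\bar\xi(t_1),\cdot)$ is locally H\"older, so it maps the zero-dimensional set $\bS\setminus\Sigma^0$ to a null set. On the open set of times at which $\bar\xi\in\Sigma^0$, the function $h$ is locally Lipschitz with $|h'|\leq\lambda(\xi)$. Since $h([t_1,t_2])$ contains $[0,h(t_2)]$, comparing Lebesgue measures gives
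$$
d(\bar\xi(t_1),\bar\xi(t_2))\leq\int_{t_1}^{t_2}\lambda(\xi(t))\,dt.
$$
By \eqref{eq:finite}, $\bar\xi(t)$ converges in the complete space $\bS$ as $t\to\infty$. Then its lift $\xi(t)$ converges in $\mathcal D$. But $\lambda$ is locally bounded below by positive constants, and this contradicts \eqref{eq:finite}.

\medskip\noindent\emph{Step 4: $\Sigma_c=\bS$ for almost every $c\in(s_0,s)$.}

A leaf which meets several levels in $[s_0,s]$ defines the same point of $\bS$ at each of them, since it is a limit of leaves in $\Sigma^0$. Let $Z\subset\bS$ be the countable set of points defined by exceptional leaves.

Suppose that $p\notin Z$ lies in $\Sigma_c\cap\Sigma_{c'}$, where $s_0\leq c<c'\leq s$. Both $\gamma_c$ and $\gamma_{c'}$ are smooth conformal metrics near $p$, so $v(\cdot,c')-v(\cdot,c)$ is bounded there. Along a leaf of $\Sigma^0$ near $p$, the time the gradient flow takes to go from $N_c$ to $N_{c'}$ is
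$$
\int_c^{c'}V\,dr=\int_c^{c'}r^2v_r\,dr\leq s^2\big(v(\cdot,c')-v(\cdot,c)\big),
$$
which is uniformly bounded. By continuity of the complete flow of $\nabla r$, the leaf representing $p$ in $\Sigma_c$ also reaches $N_{c'}$. Hence $p\in\Sigma_e$ for all $e\in[c,c']$.

With Step 2, this shows that $\bS\setminus Z\subset\Sigma_c$ for every $c\in(s_0,s)$. Applying Step 2 to the countably many points of $Z$ completes Step 4, and the lemma follows from Step 3.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proper}]
By Lemmas \ref{lem:torus} and \ref{lem:circle}, there are arbitrarily large $c$ for which $N_c/G$ is compact. Fix one. Since $r$ is $G$-invariant and unbounded, there are points $q_j\in\{r>c\}$ whose distance from $N_c$ tends to infinity.

If $\{r\leq c\}/G$ were not compact, there would be points $p_j\in\{r<c\}$ with the same property. A minimising geodesic from $p_j$ to $q_j$ crosses $N_c$. After moving it by an element of $G$, we may assume that it does so in a fixed compact set. A subsequence of these geodesics then converges to a line. By the splitting theorem \cite{CG}, $X$ is the product of $\bbR$ and a Ricci-flat $3$-manifold. So $X$ is flat, contrary to $W^+\neq0$.

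Thus $\{r\leq c\}/G$ is compact, and $r$ attains its minimum. The field $K$ vanishes at a minimum point, so $G$ fixes that point and is compact. Hence $\{r\leq c\}$ is compact.
\end{proof}

\section{Critical points and asymptotics}\label{sec:end}

In this section and the next we assume only that the sets $\{r\leq c\}$ are compact. Completeness of $g$ is not used. Evaluating \eqref{eq:lap} at a minimum of $r$ gives $\varepsilon=1$. Then $r$ has no local maximum, so it is unbounded. The field $K$ is tangent to the compact levels, hence complete. The closure $G$ of its flow fixes a minimum point of $r$, so it is a torus in $U(2)$, of dimension one or two.

\subsection{Weights}
The critical points of $r$ are the zeros of the holomorphic Killing field $K$, so $r$ is a Morse--Bott function. At a critical point $p$ the Hessian of $r$ commutes with $J$ and has eigenvalues $a_p,a_p,b_p,b_p$. The flow of $K$ acts on $T_pX$ as $\mathrm{diag}(e^{ia_pt},e^{ib_pt})$. We call $(a_p,b_p)$ the \emph{weights} at $p$. By \eqref{eq:lap},
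\begin{equation}\label{eq:weights}
\sigma(p):=a_p+b_p=\frac1{2r(p)^2}.
\end{equation}
So $p$ is either a local minimum or an isolated \emph{saddle} of index two, with weights $(-k,l)$ and $0<k<l$.

Since $X$ is connected and only the indices $0$ and $2$ occur, Morse theory gives the following. The local minima form a single connected set $F=N_{r_0}$, which is a point or a compact complex curve. The regular levels are connected. Up to homotopy, $X$ is obtained from $F$ by attaching $2$-cells. Every gradient line starts at a critical point, and either ends at a saddle or crosses all higher levels.

By \eqref{eq:weights}, $\sigma$ decreases as $r$ increases. This is a fixed point version of LeBrun's observation \cite{L2} that the anticanonical bundle is positive.

\begin{lemma}\label{lem:weights}
Suppose that a gradient line runs from a critical point $p$ to a critical point $p'$.
\begin{enumerate}
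\item If $l>0$ and $\exp(2\pi K/l)$ fixes the line pointwise, then $\sigma(p)-\sigma(p')$ is a positive integer multiple of $l$.
\item The point $p$ is an isolated minimum of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\varphi=\exp(2\pi K/l)$ commutes with the holomorphic flow of $\nabla r$, so $\det_\bbC d\varphi$ is constant along the line. Its values at the two ends are $e^{2\pi i\sigma(p)/l}$ and $e^{2\pi i\sigma(p')/l}$. Together with \eqref{eq:weights} this proves (1).

If $p$ is not an isolated minimum, its weights are $(-k,l)$ with $0\leq k<l$. The gradient lines leaving $p$ sweep out a $K$-invariant surface, tangent at $p$ to the eigenspace of $l$. The map $\varphi$ restricts to an isometry of this surface whose differential at $p$ is the identity, so it fixes the surface pointwise. But $\sigma(p)-\sigma(p')<\sigma(p)\leq l$, contradicting (1).
\end{proof}

If $F$ is a curve, it follows that there are no saddles. In this case $G$ is a circle which acts freely on $X\setminus F$. If $F$ is a point $p_0$, we denote its weights by $0<a\leq b$. The stable manifold of every saddle then descends to $p_0$.

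We record what this gives in the toric case. Suppose that $F=\{p_0\}$ and that $G$ lies in a $2$-torus $\bbT$ of isometries. Then $\bbT$ fixes every critical point and acts on its tangent space as a maximal torus of $U(2)$. Stabilisers are constant along leaves. So exactly two leaves issuing from $p_0$ have non-trivial stabiliser. We call them the \emph{axes}; the periods of $K$ on them are $2\pi/a$ and $2\pi/b$. The stable manifold of a saddle is fixed by a circle in $\bbT$, so it is one of the axes. In particular there are at most two saddles.

If the first axis ends at a saddle, we write the weights there as $(-a,l_1)$; otherwise we set $l_1=a$. Similarly, the second axis ends at a saddle with weights $(-b,l_2)$, or else we set $l_2=b$. On a high level $N_c$ the torus acts freely outside two circle orbits. These have circle stabilisers, and $K$ has periods $2\pi/l_1$ and $2\pi/l_2$ on them. Thus $N_c/\bbT$ is a closed interval, and $N_c$ is $S^1\times S^2$, $S^3$ or a lens space.

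\begin{lemma}\label{lem:finite}
There are finitely many saddles.
\end{lemma}

\begin{proof}
If $\dim G=2$ we have just seen that there are at most two. If $K$ has period $2\pi/\lambda$, all weights lie in $\lambda\bbZ$, so $\sigma\geq\lambda$. By \eqref{eq:weights} the critical set is then compact.
\end{proof}

\subsection{The volume function}
Let $A(c)$ be the $g_K$-volume of $\{r\leq c\}$.

\begin{lemma}\label{lem:volume}
\leavevmode
\begin{enumerate}
\item For regular $c$ we have $A(c)=\int_{N_c}\eta\wedge\mu$. The function $A$ is $C^1$ on $(r_0,\infty)$, with $A'(c)=\int_{N_c\cap X^*}v_r\,\eta\wedge\mu$.
\item There are constants $A_\infty>0$, $\alpha\geq0$ and $\beta$ such that, above the largest critical value,
$$
A(c)=A_\infty\big(1-\alpha c^{-1}-\beta c^{-2}\big).
$$
\item If $F$ is a point, then
\begin{equation}\label{eq:alpha}
\frac{A_\infty\,\alpha}{4\sqrt2\pi^2}=\frac{\sqrt{a+b}}{ab}-\sum_{\text{saddles }(-k,l)}\frac{\sqrt{l-k}}{kl}.
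\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:lap}, the divergence theorem and \eqref{eq:metric},
$$
A(c)=\int_{\{r\leq c\}}r^{-4}\,d\mathrm{vol}_g=c^{-2}\int_{N_c}|\nabla r|=\int_{N_c}\eta\wedge\mu .
$$
By the coarea formula, $A$ is a primitive of $c^{-4}\int_{N_c\cap X^*}|\nabla r|^{-1}$, which equals $\int_{N_c\cap X^*}v_r\,\eta\wedge\mu$. In Morse coordinates one sees that a ball of radius $\delta$ around an isolated critical point contributes $O(\delta^2)$ to this integral, uniformly in $c$. So the integral is continuous in $c$, which proves (1).

The rest is the Duistermaat--Heckman computation \cite{DH}. Recall that $\omega=dH\wedge\eta+V\mu$ with $H=-1/r$. The forms $d\eta$ and $\mu$ are annihilated by $K$, so $d\eta\wedge\mu=0$ and $d\eta\wedge d\eta=0$. At regular values we get
$$
\frac{dA}{dH}=\int_{N_c}\eta\wedge\omega,\qquad\frac{d^2A}{dH^2}=\int_{N_c}\eta\wedge d\eta,
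$$
and the last integral is locally constant. Since $A$ is positive and increasing, (2) follows.

If $F$ is a point, Stokes' theorem expresses the last integral as a sum over small spheres around the critical points below $N_c$. The linear model shows that $p$ contributes $4\pi^2/(a_pb_p)$. As $A$ is $C^1$, and $A$ and $A'$ tend to zero at $r_0$,
$$
A(c)=2\pi^2\sum_{r(p)<c}\frac1{a_pb_p}\Big(\frac1{r(p)}-\frac1c\Big)^2 .
$$
We obtain \eqref{eq:alpha} by taking the coefficient of $1/c$ and using \eqref{eq:weights}.
\end{proof}

\subsection{The transverse metric at infinity}
Fix $c_1$ above all critical values and put $N=N_{c_1}$. The flow of $\partial_r=V\nabla r$ identifies $\{r\geq c_1\}$ with $[c_1,\infty)\times N$, equivariantly for any connected group of isometries. The $\gamma_r$ become an increasing family of mutually conformal, $K$-invariant transverse metrics on $N$.

\begin{lemma}\label{lem:limit}
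As $r\to\infty$, $\gamma_r$ converges uniformly to a smooth transverse metric $\gamma_\infty$ of curvature $1$.
\end{lemma}

\begin{proof}
Work on a small transverse disc in $N$, and let $v_\infty=\lim_{r\to\infty}v(\cdot,r)$. By Lemma \ref{lem:volume} the integrals of $e^{v(\cdot,r)}$ over the disc are bounded. By monotone convergence, $v\to v_\infty$ and $e^v\to e^{v_\infty}$ in $L^1_{\mathrm{loc}}$. The superharmonic functions $\bar v$ of Lemma \ref{lem:average} increase to $v_\infty$ as $s\to\infty$. So $v_\infty$ is superharmonic, and the equality in \eqref{eq:key} gives
$$
-\Delta_0v_\infty=2e^{v_\infty}
$$
as distributions. By Brezis and Merle \cite{BM}, if a function on a plane domain and its Laplacian are locally integrable, then its exponential is in $L^p_{\mathrm{loc}}$ for all finite $p$. Elliptic regularity now shows that $v_\infty$ agrees almost everywhere with a smooth solution. Being superharmonic, it agrees with it everywhere. The convergence is locally uniform by Dini's theorem.
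\end{proof}

Let $\mu_\infty$ be the area form of $\gamma_\infty$. We give $N$ the volume form $\eta\wedge\mu_\infty$, which is the same for every $1$-form $\eta$ with $\eta(K)=1$. Transverse integration by parts is valid for $K$-invariant functions, because $d\eta\wedge\zeta=0$ on $N$ for every $1$-form $\zeta$ with $\zeta(K)=0$.

If $G$ is a circle, then $\Sigma=N/G$ with the metric $\gamma_\infty$ is a compact oriented orbifold of curvature $1$. It is therefore the quotient of the unit sphere by a finite subgroup of $SO(3)$ \cite[Chapter 13]{Th}.

\begin{lemma}\label{lem:football}
\leavevmode
\begin{enumerate}
\item If $F$ is a point and $G$ lies in a $2$-torus $\bbT$ of isometries, then $l_1=l_2$.
\item In all cases, $\int_N|d\psi|^2_{\gamma_\infty}\geq2\int_N\psi^2$ for every smooth $K$-invariant function $\psi$ of mean zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\bbT=\bbR^2/2\pi\bbZ^2$ and choose $Y\in\bbR^2$ with $\det(Y,K)=1$. Where $\bbT$ acts freely, $\gamma_\infty=d\varrho^2+h(\varrho)^2dy^2$, with $\varrho$ the arclength on $N/\bbT$ and $h=|Y|_{\gamma_\infty}$. We have $h''+h=0$, and $h$ vanishes exactly at the two ends. So $h=C\sin\varrho$ with $0\leq\varrho\leq\pi$.

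Let $\nu_i\in\bbZ^2$ be a primitive generator of the stabiliser of the $i$th circle orbit. The period of $K$ on this orbit is $2\pi/|\det(\nu_i,K)|$. Hence $|\det(\nu_i,K)|=l_i$, and $\nu_i\equiv\pm l_iY$ modulo $K$. The field $\nu_i$ rotates a disc transverse to the orbit with period $2\pi$. Smoothness of $\gamma_\infty$ at the centre of this disc gives $l_iC=1$.

(2) If $G$ is a circle, $\psi$ lifts to the unit sphere, whose first non-zero eigenvalue is $2$. If $\dim G=2$, then $\psi$ is a function of $\varrho$, and the volume form pushes forward to a multiple of $\sin\varrho\,d\varrho$. The inequality is then the one for rotationally symmetric functions on the unit sphere.
\end{proof}

From now on, an estimate $O(r^{-j})$ on $[c_1,\infty)\times N$ is understood to persist under any number of differentiations by $r\partial_r$ and by vector fields on $N$.

\begin{prop}\label{prop:expansion}
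There is a $K$-invariant $1$-form $\eta_\infty$ on $N$, with $\eta_\infty(K)=1$, such that
$$
\gamma_r=\Big(1-\frac\alpha r-\frac\beta{r^2}+O(r^{-3})\Big)\gamma_\infty,\qquad
V=\alpha+\frac{\alpha^2+2\beta}r+O(r^{-2}),\qquad
\eta=\eta_\infty+O(r^{-1}).
$$
\end{prop}

\begin{proof}
Write $\gamma_r=(1-f)\gamma_\infty$ and $t=\log r$. The function $f$ is $K$-invariant, satisfies $0<f<1$, and tends to zero uniformly. By Lemma \ref{lem:volume} its mean over $N$ is $f_0=\alpha e^{-t}+\beta e^{-2t}$. Taking the divergence and gradient with respect to $\gamma_\infty$, equation \eqref{eq:toda} becomes $Lf=0$, where
$$
L\psi=\psi_{tt}+3\psi_t+2\psi+\dv\Big(\frac{\nabla\psi}{1-f}\Big).
$$
In the coordinates $(w,t)$ this is a uniformly elliptic operator in divergence form with bounded coefficients. The De Giorgi--Nash--Moser and Schauder estimates \cite{GT} bound all derivatives of $f$, and hence of the coefficients of $L$, uniformly for large $t$.

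We have $Lf_0=0$, so $\psi=f-f_0$ also satisfies $L\psi=0$. Let $z(t)$ be the $L^2(N)$-norm of $\psi(\cdot,t)$. Where $z>0$, the Cauchy--Schwarz inequality and Lemma \ref{lem:football} give
$$
z(z''+3z')\geq\int_N\psi(\psi_{tt}+3\psi_t)=\int_N\frac{|\nabla\psi|^2}{1-f}-2\int_N\psi^2\geq0 .
$$
Since $z\to0$, the maximum principle yields $z(t)\leq Ce^{-3t}$. Interior estimates for $L$ then give $\psi=O(r^{-3})$, which is the first expansion.

The second follows from $V=r^2v_r=-r^2f_r/(1-f)$. Finally $\eta(\partial_r)=0$, so $\eta$ is a family of $1$-forms on $N$. By \eqref{eq:deta} and the expansion of $V$, we have $\partial_r\eta=V_y\,dx-V_x\,dy=O(r^{-2})$. Integrating in $r$ gives the third expansion.
\end{proof}

\section{A second Killing field}\label{sec:second}

We now suppose that $G$ is a circle, and show that it lies in a $2$-torus of isometries. Let $S$ be the set of orbifold points of $\Sigma=N/G$.

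\begin{lemma}\label{lem:two}
The set $S$ has at most two points.
\end{lemma}

\begin{proof}
If $F$ is a curve, $S$ is empty. Let $F=\{p_0\}$. The sign of the right hand side of \eqref{eq:alpha} is unchanged when all weights are multiplied by a positive constant. So we may use the integer weights of the effective circle action. Then $a$ and $b$ are coprime. Put $n=a+b$, and let $q$ be the number of saddles with weights of the form $(-1,l)$.

The leaves issuing from $p_0$ with non-trivial stabiliser correspond to those of $a,b$ which exceed $1$. Each of them either reaches $N$ or ends at a saddle with $k>1$, and every saddle with $k>1$ arises in this way. The leaf issuing from any saddle has stabiliser of order $l\geq2$, and it reaches $N$ by Lemma \ref{lem:weights}. Thus $\#S$ is $q$ plus the number of weights at $p_0$ which exceed $1$.

At a saddle with weights $(-1,l)$, \eqref{eq:weights} gives $0<l-1<n$, so $2\leq l\leq n$. The function $\sqrt{l-1}/l$ decreases for $l\geq2$. Since $\alpha\geq0$, \eqref{eq:alpha} implies
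$$
\frac{\sqrt n}{ab}\geq q\,\frac{\sqrt{n-1}}n,\qquad\text{so}\qquad(qab)^2\leq\frac{n^3}{n-1}<(n+1)^2 .
$$
Hence $qab\leq a+b$. If $a=b=1$ this gives $q\leq2$. If $a=1<b$ it gives $q\leq1$. If $1<a<b$ it gives $q=0$. In each case $\#S\leq2$.
\end{proof}

The quotient of the sphere by a non-cyclic finite group of rotations has three orbifold points. So $(\Sigma,\gamma_\infty)$ is the quotient by a cyclic group, possibly trivial. It therefore has a circle of rotations fixing each point of $S$.

A leaf in $\Sigma\setminus S$ cannot issue from a saddle, so it issues from $F$ and meets every level above $r_0$. Thus $\gamma_r$ is defined on $\Sigma\setminus S$ for all $r>r_0$, and is smooth on $(\Sigma\setminus S)\times(r_0,\infty)$. If $c$ is a regular value, $\Sigma\setminus S$ is the complement of a finite set in the compact Riemann surface $\Sigma_c=N_c/G$. This identifies $\Sigma_c$ with $\Sigma$ as a Riemann surface, and the orbifold points of $\Sigma_c$ lie in $S$. For $r$ near $c$, the $\gamma_r$ form a smooth family of orbifold metrics on $\Sigma_c$.

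\begin{lemma}\label{lem:rotation}
Let $\tau$ be an orientation preserving isometry of $(\Sigma,\gamma_\infty)$ which fixes each point of $S$. Then $\tau^*\gamma_r=\gamma_r$ for all $r>r_0$.
\end{lemma}

\begin{proof}
Set
$$
\psi_r=\log\frac{\mu_r}{\tau^*\mu_r},\qquad Q_r=r^2(\mu_r-\tau^*\mu_r),\qquad E(r)=\int_\Sigma|Q_r| .
$$
We show that $E$ is convex, by a form of Kato's inequality.

The forms $\partial_r\mu_r=v_r\mu_r$ are positive and depend continuously on $r$ at each point of $\Sigma\setminus S$. Their total mass is a constant multiple of $A'(r)$, which is continuous by Lemma \ref{lem:volume}. By Scheff\'e's lemma they depend continuously on $r$ in $L^1(\Sigma)$. So $r\mapsto Q_r$ is a $C^1$ curve in $L^1(\Sigma)$. In particular $E$ is continuous, and for each $c>r_0$ the function
$$
E_c(r)=\int_\Sigma\sgn(\psi_c)\,Q_r
$$
is $C^1$. It satisfies $E_c\leq E$, with equality at $r=c$.

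Let $c$ be a regular value. The map $\tau$ is holomorphic and fixes the orbifold points of $\Sigma_c$, so it lifts to the orbifold charts. Hence $\psi_r$ and $Q_r$ are smooth on the orbifold $\Sigma_c$, jointly with $r$ near $c$. Both $\gamma_r$ and $\tau^*\gamma_r$ satisfy \eqref{eq:toda}, so $\partial_r^2Q_r=-\Delta_0\psi_r\,dx\wedge dy$. Integration by parts gives
$$
E_c''(c)=-\lim_{j\to\infty}\int_\Sigma\tanh(j\psi_c)\,\Delta_0\psi_c\,dx\wedge dy\geq0 .
$$
At every regular value, then, $E$ is touched from below by a smooth function with non-negative second derivative there. So $E$ is convex on each interval of regular values. At each of the finitely many critical values $c>r_0$ we have $E'(c-)\leq E_c'(c)\leq E'(c+)$. Hence $E$ is convex on $(r_0,\infty)$.

As $r\to r_0$ we have $E(r)\leq Cr^2A(r)\to0$. As $r\to\infty$, Proposition \ref{prop:expansion} gives $E(r)\leq C/r$. A non-negative convex function with these limits vanishes identically.
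\end{proof}

\begin{prop}\label{prop:toric}
The group $G$ is contained in a $2$-torus of isometries of $g$.
\end{prop}

\begin{proof}
Let $Y$ generate a circle of rotations of $(\Sigma,\gamma_\infty)$ fixing $S$, and view it as a vector field on the orbifold $(c_1,\infty)\times\Sigma$. By Lemma \ref{lem:rotation} it preserves $\gamma$. By \eqref{eq:mono} and \eqref{eq:deta} it also preserves $V$ and $d\eta$. So $\iota_Yd\eta$ is closed. As $H^1(\Sigma;\bbR)=0$, it equals $-dh$ for some function $h$.

Let $\widetilde Y$ be the lift of $Y$ to $\{r>c_1\}$ with $\eta(\widetilde Y)=h$. It preserves $\eta$, so by \eqref{eq:metric} it is a Killing field. It is not a multiple of $K$.

The set $F$ is either a point or homeomorphic to $\Sigma\cong S^2$, so $X$ is simply connected. Einstein metrics are real analytic. By Nomizu's theorem \cite{N}, a Killing field on a connected open subset of a simply connected analytic Riemannian manifold extends to the whole manifold. The extension of $\widetilde Y$ preserves $r$, $J$ and $K$, and it is complete because the levels of $r$ are compact. It is tangent to $F$, so it vanishes at some point of $F$. The commuting flows of $K$ and $\widetilde Y$ fix this point. The closure of the group they generate is therefore a torus in $U(2)$, of dimension two.
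\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm_main2}}
The hypothesis says that the sets $\{r\leq c\}$ are compact, so Sections \ref{sec:end} and \ref{sec:second} apply. Either $G$ is a $2$-torus, or it lies in one by Proposition \ref{prop:toric}. Call this torus $\bbT$. There are two cases, according to the constant $\alpha\geq0$ of Lemma \ref{lem:volume}.

\medskip\noindent\emph{The case $\alpha>0$.}
Put
$$
R=\sqrt\alpha\,r,\qquad T_0=\sqrt\alpha\,K,\qquad\eta_0=\eta_\infty/\sqrt\alpha,\qquad g_0=dR^2+R^2\gamma_\infty+\eta_0^2.
$$
By \eqref{eq:metric} and Proposition \ref{prop:expansion}, the coefficients of $g-g_0$ in the local coframe $dr$, $\eta_\infty$, $r\,dx$, $r\,dy$ are $K$-invariant and $O(r^{-1})$. Differentiating such a function along the dual frame gains a factor $r^{-1}$. The connection coefficients of $g_0$ in this frame are also $K$-invariant and $O(r^{-1})$. Hence $|\nabla^j(g-g_0)|\leq C_jR^{-1-j}$ for all $j$. In particular $g$ is complete.

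The manifold $N$ is $S^1\times S^2$, $S^3$ or a lens space. We saw this in Section \ref{sec:end} when $F$ is a point, and otherwise $N$ is a circle bundle over $S^2$. The torus $\bbT$ acts on the end through its action on $N$. It preserves $(\eta_0,T_0,\gamma_\infty)$, and $T_0$ lies in its Lie algebra. So $g$ is toric ALF in the sense of Section \ref{sec:alf}. It is not K\"ahler, since $W^+\neq0$. By Theorem \ref{thmBG} it belongs to one of the first four families.

\medskip\noindent\emph{The case $\alpha=0$.}
We first show that $F$ is not a point. If it were, Lemma \ref{lem:football} would give $l_1=l_2$, and there would be three possibilities.
\begin{itemize}
\item There is no saddle. The right hand side of \eqref{eq:alpha} is $\sqrt{a+b}/(ab)>0$.
\item There is one saddle. It cannot lie on the second axis, for then $l_2>b\geq a=l_1$. So it lies on the first axis and has weights $(-a,b)$. The right hand side of \eqref{eq:alpha} is $(\sqrt{a+b}-\sqrt{b-a})/(ab)>0$.
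\item There are two saddles, with weights $(-a,l)$ and $(-b,l)$. Lemma \ref{lem:weights}(1), applied to the second axis, gives $l-a\in b\bbZ$. By \eqref{eq:weights}, $0<l-a<a+b\leq2b$. Hence $l=a+b$, and the right hand side of \eqref{eq:alpha} is
$$
\frac{(a+b)^{3/2}-a^{3/2}-b^{3/2}}{ab(a+b)}>0 .
$$
\end{itemize}
Each possibility contradicts $\alpha=0$.

So $F$ is a curve, there are no saddles, and $(\Sigma,\gamma_\infty)$ is the unit sphere. By Lemma \ref{lem:rotation} every $\gamma_r$ is $SO(3)$-invariant. Lemma \ref{lem:volume} then gives $\gamma_r=(1-\beta r^{-2})\gamma_\infty$ for all $r>r_0$, and $\beta=r_0^2$ because $A$ tends to zero at $r_0$. By \eqref{eq:mono} and \eqref{eq:deta},
$$
V=\frac{2\beta r}{r^2-\beta},\qquad d\eta=-2\beta\mu_\infty .
$$
By \eqref{eq:weights} the non-zero weight along $F$ is $1/(2\beta)$, so $K$ has period $4\pi\beta$. Thus $\vartheta=\eta/(2\beta)$ is a connection form of period $2\pi$ with $d\vartheta=-\mu_\infty$. With $R^2=8\beta r$ and $R_0^2=8\beta r_0$, formula \eqref{eq:metric} becomes
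$$
g=\frac{dR^2}{1-R_0^4/R^4}+\frac{R^2}4\Big(\big(1-R_0^4/R^4\big)\vartheta^2+\gamma_\infty\Big),\qquad R>R_0 ,
$$
and $X$ is obtained by adding the sphere $F$ at $R=R_0$. This is the Eguchi--Hanson metric, which is complete. Its orientation is the reversed one because $W^+\neq0$. \qed

\subsection{Proof of Theorem \ref{thm_main}}
If $W^+\not\equiv0$, Proposition \ref{prop:proper} shows that the hypothesis of Theorem \ref{thm_main2} holds, and we are done.

Suppose that $W^+\equiv0$. We must show that the Lee form vanishes. Let $B_R$ and $\chi$ be as in Section \ref{sec:proper}. By Theorem \ref{thm:D}(1),
$$
\int\chi^2|\theta|^2=-4\int\chi\langle d\chi,\theta\rangle,\qquad\text{so}\qquad\int_{B_R}|\theta|^2\leq16\int|d\chi|^2\leq CR^2 .
$$
As this holds for every $R$, the integrals $\int|d\chi|^2|\theta|^2$ are bounded independently of $R$. Since $d\theta$ is anti-self-dual,
$$
\int\chi^2|d\theta|^2=-\int\chi^2\,d\theta\wedge d\theta=2\int\chi\,d\chi\wedge\theta\wedge d\theta\leq C\Big(\int_{X\setminus B_R}\chi^2|d\theta|^2\Big)^{1/2}.
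$$
This shows first that $d\theta\in L^2$, and then, on letting $R\to\infty$, that $d\theta=0$.

On the universal cover write $\theta=2\,dh$. The equation $2\dv\theta=|\theta|^2$ becomes $\Delta e^{-h}=0$. A positive harmonic function on a complete manifold of non-negative Ricci curvature is constant \cite{Y}. So $\theta=0$ and $(g,J)$ is K\"ahler. \qed

\end{document}
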